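\documentclass[a4paper,conference]{IEEEtran}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[cmex10]{amsmath}

\newcommand{\F}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}

\begin{document}
\title{Polarization for Second-Order Optimal\\ Lossy Compression in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, lossy source codes are constructed that attain the optimal second-order rate with polynomial-time encoding and decoding. They come from a new polarization process for the $m$-user binary input multiple access channel. Linear maps, applied by each user separately, turn $n$ channel uses into only $o(\sqrt n)$ successive blocks per user. Given the output and the past, each block is essentially uniform on a subcube, apart from one bit, and the subcube can be computed in polynomial time. The consequence is an efficient type covering lemma: for every sequence and every compatible joint type $\Pi$, a partner sequence of that joint type is described with $nI(\Pi)+n^{1/2-K/\log\log n}$ bits, for any fixed $K$. Thus, for every discrete memoryless source, polynomial-time codes come within $o(\sqrt n)$ bits of the best code of the same length, and they achieve the rate-dispersion function. In quasi-polynomial time the excess falls to $n^{1/3+\alpha}$ bits, for any $\alpha>0$. Applications to exact channel simulation and to the Gaussian source are also given.
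\end{abstract}

\section{Introduction}
Channel polarization \cite{ari} replaces $n$ independent uses of a binary input channel by $n$ successive channels, nearly all of which are close to noiseless or close to useless. Abbe and Telatar \cite{at} identified the limits of this process for the $m$-user binary input multiple access channel (BMAC). They are equivalent to linear deterministic channels, so that given the output, the inputs are uniform on an affine subspace. They also observed that several virtual binary users can emulate an arbitrary input distribution. The same technique compresses sources: Korada and Urbanke \cite{ku} polarize the test channel and let the encoder sample the synthetic inputs one after the other.

The first-order limits being attained, attention turned to the speed at which efficient codes approach them. The gap of polar codes is polynomially small \cite{gx,hau}. Large kernels reduce the loss to $n^{1/2+\alpha}$ bits per block, for any $\alpha>0$, on the erasure channel \cite{fhmv}, on symmetric channels \cite{gry}, and in source and multi-user problems \cite{wang}. This approach stops at $\sqrt n$. If only $o(\sqrt n)$ synthetic channels failed to polarize, one would obtain a channel code that violates the converse of \cite{ppv} whenever the dispersion is positive.

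The fine behavior of optimal codes is decided at exactly this scale. Under mild regularity conditions, the least number of bits that describes $n$ symbols of a memoryless source within distortion $d$, except with probability $\e\in(0,1)$, is
\begin{align}
nR(d)+\sqrt{nV(d)}\,Q^{-1}(\e)+o(\sqrt n). \label{disp}
\end{align}
Here $R$ is the rate-distortion function, $V$ is the rate-dispersion function and $Q$ is the Gaussian tail \cite{ik,kv}. Achievability follows from the type covering lemma \cite{ck}, whose encoder searches an exponentially large codebook. Searching blocks of logarithmic length is efficient \cite{gvw}, but loses $n^{1-o(1)}$ bits. To our knowledge, no polynomial-time scheme was known to attain \eqref{disp}, even for fair coin flips under Hamming distortion.

In this paper, we prove a polynomial-time type covering lemma whose excess length is
\begin{align}
\Delta_n:=n^{1/2-K/\log\log n} \label{delta}
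\end{align}
bits, for any fixed $K>0$. This is smaller than $\sqrt n$ divided by any power of $\log n$, and \eqref{disp} follows. The codes are universal, and the guarantee holds for each individual source sequence.

In contrast to the works above, we do not ask that a synthetic channel be noiseless or useless for all outputs at once. We ask that the posterior be extremal in the sense of \cite{at} \emph{for the output at hand}, the subspace being allowed to depend on that output. The converse of \cite{ppv} does not limit this kind of polarization, because the $\sqrt n$ fluctuations can be carried by the dimensions of the subspaces. The difficulty is to obtain it with posteriors that remain computable. We do so by interleaving random parities in such a way that almost all of the inference is Gaussian elimination.

Finally, we give two further applications. Any discrete memoryless channel can be simulated exactly, in polynomial time, with $nC+o(\sqrt n)$ bits on average. The Gaussian source can be quantized in polynomial time at its optimal second-order rate.

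\section{The Polarization Process}\label{cons}
Consider an $m$-user BMAC with independent uniform inputs $X[1],\dots,X[m]$ and a finite output alphabet. We handle the users in turn, counting the inputs of earlier users as part of the output. Until Section~\ref{speed} it is therefore enough to consider i.i.d.\ pairs $(X_i,Y_i)$ with $X_i\in\F_2$.

Logarithms are in base 2, $h$ is the binary entropy function, and distances between laws are in total variation. Algorithms may toss coins of rational bias. Emulating these with polynomially many fair coins changes probabilities by exponentially small amounts, which we ignore.

\begin{definition}
The \emph{softness} of $p\in[0,1]$ is
$$\kappa(p):=\beta^2\sqrt{1-\beta^2},\qquad \beta:=1-2p.$$
It vanishes exactly for $p\in\{0,\frac12,1\}$. If $\mu$ is a product of Bernoulli$(p_i)$ laws, we put $\kappa(\mu):=\sum_i\kappa(p_i)$. We call $\mu$ \emph{almost extremal} if at most one coordinate, called the soft one, has $\kappa(p_i)>0$.
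\end{definition}
Once its soft coordinate is fixed, an almost extremal law is uniform on a subcube. We will use the standard bounds
\begin{align}
1-\beta^2\le h(p)\le\sqrt{1-\beta^2}. \label{hb}
\end{align}
The process has two integer parameters: a spacing $D$, which is a multiple of 16, and a number of copies $g\ge D^2$.

\begin{definition}\label{stream}
A \emph{stream} of length $N$, width $b$ and duration $T=2Db$ consists of the following.
\begin{itemize}
\item A random \emph{seed} $\Omega$, independent of $(X^N,Y^N)$.
\item A \emph{padded input} $\tilde X$, made of $X^N$ and of further independent uniform bits whose number is fixed by $\Omega$.
\item \emph{Blocks} $V_0,\dots,V_{T+1}$, which are linear functions of $\tilde X$ fixed by $\Omega$, with $V_1,\dots,V_T\in\F_2^b$ and $V_{T+1}=\tilde X$.
\item A \emph{predictor}, which maps $(\Omega,y^N,v_0,\dots,v_{t-1})$ to an almost extremal law $\mu_t$ for $V_t$. The law $\mu_0$ is uniform and $\mu_{T+1}$ is a point mass.
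\end{itemize}
Let $H_t$ be the entropy of $\mu_t$ for $1\le t\le T$, with the convention that $H_t=b$ for $t\le0$ and $H_t=0$ for $t>T$. We require $|H_t-H_{t-1}|\le2$, for all $t$ and all arguments of the predictor.
\end{definition}

Let $\pp$ be the true law of $(\Omega,Y^N,V_0,\dots,V_{T+1})$. Let $\qq$ be the law obtained by drawing $(\Omega,Y^N)$ as under $\pp$ and then each $V_t$ from $\mu_t$. The \emph{error} of the stream is the distance between $\pp$ and $\qq$. Its \emph{activity} is
$$\E_\qq\Big[\sum_{t=1}^T\kappa(\mu_t)+\sum_{t}|H_t-H_{t-1}|\Big].$$

The process starts from the stream with $N=b=1$ in which $V_0$ is empty, $V_1=X_1$ and $V_2=\dots=V_T=0$. With the exact posterior as predictor, it has error 0 and activity at most 2.

One step of the process turns a stream of length $N$ and width $b$ into one of length $gN$, width $b':=2T=4Db$ and duration $T':=2Db'$. It has four parts.

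\emph{1) Columns.} Take $g$ independent copies of the stream, with independent seeds. Draw independent uniform delays $\phi_1,\dots,\phi_g\in\{0,\dots,T-1\}$. For $1\le a\le b'$, the \emph{column} $W_a$ is the concatenation of the blocks $V^{(i)}_{a-\phi_i}$ over the copies $i$ for which $1\le a-\phi_i\le T$.

\emph{2) Offsets.} Make one \emph{dummy run} of each copy, that is, draw a fresh sample from $\qq$ given the seed of that copy. Let $\bar H_a$ be an integer within 1 of the total predicted entropy, in the dummy runs, of the blocks that form column $a$.

\emph{3) Parities.} For $r\ge1$ let $Z_{a,r}:=\langle G_{a,r},W_a\rangle$, where the $G_{a,r}$ are independent uniform binary vectors. For $r\le0$ let $Z_{a,r}$ be a new padding bit.

\emph{4) Interleaving.} Put $r_a(t):=\bar H_a-aD+t$ and
\begin{align}
V'_t:=\big(Z_{a,r_a(t)}\big)_{1\le a\le b'},\qquad 1\le t\le T'. \label{inter}
\end{align}
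The block $V'_0$ consists of the $V_0^{(i)}$ and of the $Z_{a,r}$ with $1\le r\le r_a(0)$. The block $V'_{T'+1}$ consists of the $V^{(i)}_{T+1}$ and of the new padding bits that occur in \eqref{inter}.

The new seed comprises the old seeds, the delays, the offsets and the $G_{a,r}$. The new predictor is given in Section~\ref{all}.

\subsection{Discussion}
Each new block takes one more parity from every column. The parities of a column look uniform until their number approaches its entropy, and shortly afterwards they determine it. The offsets make the columns cross this threshold in order, about $D$ blocks apart. At any time, some columns are thus known, one is in transition, and the others supply uniform bits.

A transition creates only a constant amount of softness, so a column formed from $g$ copies has softness $O(g/D)$. Exhaustive search is needed only over this part. The entropy of a column may be far from its offset, but the \emph{change} in this deviation from one column to the next is only of order $\sqrt{g/D}$. The order of the transitions is therefore preserved as long as $g\ll D^3$. One step multiplies the length by $g$ and the number of blocks by $4D$, so the square root is beaten as soon as $g>16D^2$.

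\section{Preliminary Results}
Summary: Section~\ref{par} bounds the softness created by random parities. Section~\ref{one} shows how to predict the parities of a single column, and Section~\ref{all} shows that the properties of a stream survive a step of the process. Section~\ref{speed} counts the blocks after many steps. This is the input to the main result, Theorem~\ref{main} in Section~\ref{msol}.

Throughout, $c,C>0$ are absolute constants, and
$$\Lambda:=32g/D,\qquad \eta:=Ce^{-cD^3/g}.$$
Note that $D^3/g\le D\le g/D$.

\subsection{Random parities}\label{par}
The \emph{activity} of a sequence $p_1,\dots,p_L\in[0,1]$ is $\sum_r\kappa(p_r)$ plus the sum of the absolute increments of the sequence $1,h(p_1),\dots,h(p_L),0$.

\begin{lemma}\label{act}
Let $W$ have any law on $\F_2^k$. Let $G_1,\dots,G_L$ be independent uniform vectors and $Z_r=\langle G_r,W\rangle$. Let $p_r$ be the probability that $Z_r=1$ given $G_1,\dots,G_r$ and $Z_1,\dots,Z_{r-1}$. Then the expected activity of $p_1,\dots,p_L$ is at most $31$.
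\end{lemma}
\begin{proof}
Let $\nu_r$ be the law of $W$ given the past $(G_s,Z_s)_{s<r}$, and let $\E_r$ denote expectation given this past. Put $\pi_r=\nu_r(W)$, $\gamma_r=\sum_w\nu_r(w)^2$ and $\beta_r=1-2p_r$. Given the past, $\pi_r$ and $\beta_r$ are independent, and $\E_r\pi_r=\E_r\beta_r^2=\gamma_r$.

Write $\pi_r=1/(1+O_r)$. Each $w\neq W$ survives a parity with probability one half, so $O_{r+1}$ has mean $O_r/2$ given the past and $W$. The function $\sqrt{1-\pi}=\sqrt{O/(1+O)}$ is concave in $O$. Hence
$$\E\sqrt{1-\pi_{r+1}}\le\E\sqrt{\frac{1-\pi_r}{1+\pi_r}}\le\E\Big[\Big(1-\frac{\pi_r}4\Big)\sqrt{1-\pi_r}\Big],$$
and by telescoping, $\sum_r\E[\pi_r\sqrt{1-\pi_r}]\le4$. Moreover $\pi_r\le\sqrt{\gamma_r}$, so $1-\pi_r\ge(1-\gamma_r)/2$. It follows that
\begin{align}
\sum_r\E\big[\gamma_r\sqrt{1-\gamma_r}\big]\le4\sqrt2<6. \label{six}
\end{align}
Since $x\sqrt{1-x}$ is concave on $[0,1]$, this gives $\sum_r\E\kappa(p_r)\le6$. Next, by \eqref{hb} and independence,
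\begin{align*}
\E_r|h(p_r)-(1-\pi_r)|&\le\E_r\big[h(p_r)\pi_r+\beta_r^2(1-\pi_r)\big]\\
&\le2\gamma_r\sqrt{1-\gamma_r}.
\end{align*}
The sequence $1,1-\pi_1,\dots,1-\pi_L,0$ is monotone, so its absolute increments add up to 1. By \eqref{six}, replacing each $1-\pi_r$ by $h(p_r)$ adds at most 24 in expectation.
\end{proof}

We also need the following estimate, proved in the Appendix.
\begin{lemma}\label{conc}
If $W$ has a product law $\mu$ with $\kappa(\mu)\le\Lambda$, then for all $u>0$,
$$\Pr\big(|-\log\mu(W)-H(\mu)|\ge u\big)\le2e^{-c\min(u^2/\Lambda,\,u)}.$$
\end{lemma}

\subsection{Predicting one column}\label{one}
Let $\mu$ be a product law on $\F_2^k$ with rational parameters and $\kappa(\mu)\le\Lambda$, and let $W\sim\mu$. As in Section~\ref{cons}, $Z_r=\langle G_r,W\rangle$ for $r\ge1$, and $Z_r$ is an independent uniform bit for $r\le0$.

Let $U$ be the set of coordinates with $p_i\in[\frac14,\frac34]$, and let $R$ be its complement. For $J\in\{U,R\}$, compute an integer $\hat H_J\ge0$ within 1 of the entropy of the marginal $\mu_J$. Put $\hat H:=\hat H_U+\hat H_R$ and
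$$\T:=\big\{w:\ |-\log\mu_J(w_J)-\hat H_J|\le D/16\ \text{ for }J=U,R\big\}.$$
Let $r_0:=\max(\hat H-D/4,0)$ and $r_1:=\hat H+D/4$. The \emph{column rule} predicts the $Z_r$ in order, as follows.
\begin{itemize}
\item For $r\le r_0$, it predicts a uniform bit.
\item It then lists the $w\in\T$ that agree with $Z_1,\dots,Z_{r_0}$. For $r_0<r\le r_1$, it predicts $Z_r$ from $\mu$ conditioned on the list, and then removes the words that disagree with $Z_r$.
\item It then lets $\hat W$ be the first word of the list, and predicts $Z_r=\langle G_r,\hat W\rangle$ for $r>r_1$.
\end{itemize}
If more than $2^{2\Lambda+D}$ vectors supported on $U$ are orthogonal to $G_1,\dots,G_{r_0}$, we say that the rule \emph{overflows}, and the list is declared empty. With an empty list, the rule predicts $0$ and sets $\hat W=0$.

\begin{lemma}\label{col}
The column rule runs in time $2^{O(g/D)}$ times a polynomial in the size of its input. Suppose that each $Z_r$ is drawn from its prediction. Then:
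\begin{itemize}
\item[(i)] the law of $((G_r),(Z_r),\hat W)$ is within $\eta$ of the true law of $((G_r),(Z_r),W)$;
\item[(ii)] the expected activity of the predictions is at most $31+2D\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{hb}, $1-h(p_i)\le2\kappa(p_i)$ on $U$ and $h(p_i)\le4\kappa(p_i)$ on $R$. Therefore
$$|U|\le\hat H+2\Lambda+1,\qquad \hat H_R\le4\Lambda+1.$$
Every $w\in\T$ has $\mu_R(w_R)\ge2^{-4\Lambda-D}$. At most $2^{4\Lambda+D}$ prefixes of each length have a probability this large, so the candidates for $w_R$ can be enumerated one coordinate at a time. For each candidate, Gaussian elimination gives the at most $2^{2\Lambda+D}$ compatible values of $w_U$. This proves the bound on the running time.

By Lemma~\ref{conc}, $\mu(\T^c)\le Ce^{-cD^3/g}$. We may assume that this is at most $\frac12$, since otherwise the claims hold trivially with a larger $C$. At this cost in distance, we condition $W$ on $\T$. On $\T$ we have $|-\log\mu(w)-\hat H|\le D/8$. So $|\T|\le2^{\hat H+D/8}$, and $W$ now has min-entropy $H_\infty\ge\hat H-D/8-1$. We use three estimates.
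\begin{itemize}
\item If $r_0>0$, the leftover hash lemma \cite{ill} shows that $Z_1,\dots,Z_{r_0}$ are within $\frac12 2^{(r_0-H_\infty)/2}\le2^{-D/16}$ of being uniform and independent of the $G_r$.
\item The expected number of vectors supported on $U$ and orthogonal to $G_1,\dots,G_{r_0}$ is at most $1+2^{|U|-r_0}$. So overflow has probability at most $2^{2-3D/4}$.
\item The probability that another word of $\T$ has the same first $r_1$ parities as $W$ is at most $|\T|2^{-r_1}\le2^{-D/8}$.
\end{itemize}
Without overflow, the predictions for $r_0<r\le r_1$ are the exact conditional probabilities for the conditioned $W$. The two experiments can therefore be coupled so that, except with probability $\eta$, their parities coincide, $\hat W=W$, and these predictions are exact. This gives (i).

For (ii), apply Lemma~\ref{act} to the law of the conditioned $W$ given the first $r_0$ parities. When the coupling fails, the activity is still at most $2D$, because $r_1-r_0\le D/2$.
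\end{proof}

\subsection{Predicting all the columns}\label{all}
We now define the new predictor. Suppose that it has the estimates $\hat W_1,\dots,\hat W_{a-1}$. Together with the outputs and the $V^{(i)}_0$, these supply all the arguments that the $g$ old predictors need for the blocks of column $a$. Let $\mu^a$ be the product of their predictions, and let $\hat H_a$ be the integer $\hat H$ computed for $\mu^a$. Put
$$\tau_a^*:=aD+\hat H_a-\bar H_a,\qquad \tau^*_0:=\tau_0:=0,$$
so that $r_a(\tau_a^*)=\hat H_a$. Let $\tau_a$ be the point of the interval $[\tau_{a-1}+D/2,\ \tau_{a-1}+3D/2]$ nearest to $\tau_a^*$. The \emph{transition} of column $a$ is the time interval $(\tau_a-D/4,\ \tau_a+D/4]$.

If $\tau_a=\tau_a^*$ and $\kappa(\mu^a)\le\Lambda$, the $Z_{a,r}$ are predicted by the column rule for $\mu^a$, which also yields $\hat W_a$. Otherwise they are predicted to be uniform before the transition and 0 from then on, and $\hat W_a:=0$. The last block is predicted from the final predictions of the copies and from the padding bits already seen.

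In both cases, the entries of column $a$ are predicted to be uniform before its transition and are predicted with certainty after it, and $\hat W_a$ is known when the transition ends. The transitions are disjoint, occur in the order of the columns, and lie strictly between the times $1$ and $T'$.

The rule is therefore causal. At time $t$, the predictor knows $\hat W_a$ for all columns whose transition has ended. It knows $\mu^a$ and $\tau_a$ for the next column, and it knows that no later transition has begun. Only the column in transition can give a soft coordinate. From one time to the next, the entropies of at most two coordinates change. So Definition~\ref{stream} is satisfied.

\begin{lemma}\label{step}
Suppose that the old stream has error $\e$ and activity at most $32b$, and that $8Db'\eta\le1$. Then the new stream has error at most $g\e+2b'\eta$ and activity at most $32b'$.
\end{lemma}
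\begin{proof}
Let $\pp'$ and $\qq'$ be the two laws of the new stream. Let $\pp^*$ be the law obtained by drawing each copy from $\qq$ instead of $\pp$ and then carrying out the four parts of Section~\ref{cons}. It is within $g\e$ of $\pp'$. Under $\pp^*$, define $\mu^a$ and $\tau_a^*$ from the actual columns $W_1,\dots,W_{a-1}$. Then $\mu^a$ is the exact conditional law of $W_a$. Call column $a$ \emph{regular} if
$$\kappa(\mu^a)\le\Lambda\quad\text{and}\quad|\tau^*_a-\tau^*_{a-1}-D|\le D/2.$$

We first show that under $\pp^*$ each column is regular except with probability $\eta$. The time $t_i=a-\phi_i$ is uniform on $T$ consecutive integers and independent of copy $i$. Hence the expected softness that this copy contributes to column $a$, plus $\E|H^{(i)}_{t_i}-H^{(i)}_{t_i-1}|$, is at most $32b/T=16/D$. So $\kappa(\mu^a)$ is a sum of $g$ independent terms in $[0,1]$, and its mean is at most $\Lambda/2$. By the Chernoff bound, it exceeds $\Lambda$ with probability at most $e^{-cg/D}$.

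Write $\tilde H^{(i)}_t$ for the entropies in the dummy runs. Up to a rounding error of at most 6, the quantity $\tau^*_a-\tau^*_{a-1}-D$ equals
$$\sum_{i=1}^g\Big[\big(H^{(i)}_{t_i}-H^{(i)}_{t_i-1}\big)-\big(\tilde H^{(i)}_{t_i}-\tilde H^{(i)}_{t_i-1}\big)\Big].$$
Here we used that $H_t^{(i)}=\tilde H_t^{(i)}$ when $t\notin[1,T]$. The terms are independent and bounded by 4. They are symmetric, because the two runs of a copy are i.i.d.\ given its seed. Each has variance $O(1/D)$. By Bernstein's inequality, the sum exceeds $D/2-6$ in absolute value with probability at most $2e^{-cD^3/g}$. This proves the claim.

We next compare $\pp^*$ with $\qq'$. Given the seed and the output, the $\qq'$-probability of a string of entries is the product of their predicted probabilities. Consider a second ordering of the entries: first the $V_0^{(i)}$, then the entries of column 1, then those of column 2, and so on. Each prediction also depends only on entries that come earlier in this ordering. So we may sample $\qq'$ column by column, drawing the $G_{a,r}$ when column $a$ is reached.

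Suppose that the two experiments agree on the earlier columns, estimates included, and that columns $1,\dots,a$ are regular. Then $\tau_a=\tau^*_a$ and the column rule is used. By Lemma~\ref{col}(i), the experiments can be made to agree on column $a$, with $\hat W_a=W_a$, except with probability $\eta$. If they agree on all columns, they agree on the last block. Hence $\pp^*$ and $\qq'$ are within $2b'\eta$, which gives the bound on the error.

Finally, the activity of the new stream is at most the sum of the expected activities of its columns, and the activity of a column never exceeds $2D$. Under $\qq'$, all columns are regular except with probability $3b'\eta$. By Lemma~\ref{col}(ii), each column contributes at most $31+2D\eta+6Db'\eta\le32$.
\end{proof}

\subsection{Speed of polarization}\label{speed}
\begin{thm}\label{pol}
Fix $K,B>0$ and let $n$ be large enough. For $n$ uses of any $m$-user BMAC with rational transition probabilities, there are a seed, padded inputs, $S\le m\Delta_n$ blocks and a predictor with the following properties.
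\begin{itemize}
\item[(i)] Each block is a linear function of the padded input of one user, and the blocks determine all padded inputs.
\item[(ii)] All predictions are almost extremal, and the true law $\pp$ is within $mn^{-B}$ of the predicted law $\qq$.
\item[(iii)] The seed is sampled, and the linear maps and predictions are computed, in time polynomial in $n$ and in the size of the transition table.
\end{itemize}
For any fixed $\alpha>0$, one can instead have $S\le mn^{1/3+\alpha}$, at the price of a factor $2^{(\log n)^{O(1)}}$ in the running time.
\end{thm}
\begin{proof}
Let $s=\lceil2K\rceil+1$, $D=16\lceil A\log n\rceil$ and $g=16\cdot4^sD^2$. For a large enough constant $A$ we have $\eta\le n^{-B-2}$. Let $l=\lfloor\log n/\log g\rfloor$. After $j\le l$ steps, the length is $g^j\le n$ and the width is $(4D)^j\le g^j$. So Lemma~\ref{step} applies at each step, and the error after $j$ steps is at most $2jg^j\eta$.

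Writing $n$ in base $g$, we cover the $n$ inputs of a user by fewer than $g$ streams of each length $g^j$. Their errors add up to at most $2ln\eta\le n^{-B}$. We do this for each user in turn, reading the inputs of earlier users from their last blocks, and with an arbitrary posterior on events of probability zero. The errors add again. Since $4D=2^{-s}\sqrt g$, the number of blocks per user is at most
$$5gD(4D)^l\le5gD\sqrt n\,2^{-sl}.$$
This is at most $\Delta_n$, because $l=(\frac12-o(1))\log n/\log\log n$.

The total number of entries, over all copies at all levels, is polynomial in $n$. A run of the predictor calls the column rule at most once for each column, and $2^{O(g/D)}=n^{O(1)}$. The arithmetic is exact. If the old soft probabilities have denominators of $q$ bits, the new ones have denominators of $gq+O(g)$ bits, and this remains polynomial after $l$ steps. Sampling the seed takes one dummy run of each copy at each level. This proves (iii).

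For the last claim, take $D=16\lceil(\log n)^k\rceil$ and $g=\lfloor D^3/\log^2n\rfloor$, with $k\ge2$ fixed. Then $\eta=n^{-\omega(1)}$, and there are at most $n^{k/(3k-2)+o(1)}$ blocks per user. It remains to choose $k$ large.
\end{proof}

\subsection{Comment: relation to earlier constructions}
Random linear kernels are the tool of \cite{fhmv,gry,wang}. There, all parities near the threshold of a kernel count as unpolarized, whereas Lemma~\ref{act} charges only for those that are uncertain in the realization at hand. Staggering codewords in time goes back to diagonal layering \cite{fos}, and it was used for universal polar codes in \cite{hu}. In the next section, successive sampling comes from \cite{ku} and virtual users from \cite{at}. The description of a point of a subcube is the coding method for stuck memory cells \cite{kt}, and covering a type class by random permutations is due to Ahlswede \cite{ahl}.

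\section{Main Result: Covering in Polynomial Time}\label{msol}
In this section we turn Theorem~\ref{pol} into a source code. The BMAC serves as a test channel. The encoder sees its output $Y^n$ and describes a sample of its inputs $X^n\in\F_2^{mn}$ to a decoder that does not see $Y^n$. For now, the two share randomness.

Number the blocks $V_1,\dots,V_S$, let $M$ be the total length of the padded inputs, and put $\lambda:=\lceil(B+1)\log n\rceil$. Suppose that both sides know $v_1,\dots,v_{t-1}$. Let $A_t$ be the affine space of values of $V_t$ that are linearly consistent with them. Its dimension $d_t$ depends only on the seed, and $\sum_td_t=M$. Both sides identify $A_t$ with $\F_2^{d_t}$.

The encoder computes $\mu_t$ and draws its soft coordinate, if there is one. This leaves the uniform law on a subcube $C_t$, of dimension $e_t$. If $C_t\not\subseteq A_t$, the encoder fails. Otherwise it puts $r=d_t-e_t+\lambda$ and reads shared uniform vectors $w_0,\dots,w_r\in\F_2^{d_t}$. It fails if $w_1,\dots,w_r$ do not span $\F_2^{d_t}$ modulo the direction space of $C_t$. If they do, it solves the linear system, in this quotient, for
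$$v_t:=w_0+\textstyle\sum_{i=1}^rs_iw_i\in C_t,$$
and sends $r,s_1,\dots,s_r$. The solution depends on $w_0$ only through its image in the quotient, so $v_t$ is uniform on $C_t$. After the last block, the decoder knows the inputs.

\begin{lemma}\label{desc}
The decoder's output can be coupled with $(X^n,Y^n)$ so that, except with probability $7mn^{-B}$, it equals $X^n$ and the message has length at most
$$\imath(X^n;Y^n)+O(S\log n),$$
where $\imath(x^n;y^n):=mn+\log\pp(x^n|y^n)$.
\end{lemma}
\begin{proof}
Put $\e=mn^{-B}$. If the encoder fails, complete the run by sampling from $C_t$ and from the later predictions. The blocks then have law $\qq$.

A spanning failure has probability at most $S2^{-\lambda}\le\e$. If $C_t\not\subseteq A_t$, then $v_t\notin A_t$ with conditional probability at least $\frac12$. This never happens under $\pp$, so failures of this kind have probability at most $2\e$.

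Let $q_t$ be the predicted probability of the soft value drawn at step $t$, with $q_t=1$ if there is none. Except with probability $S2^{-\lambda}\le\e$, all $q_t$ are at least $2^{-\lambda}$. Except with probability $2\e$, the $\qq$-probability of the run is at most twice its $\pp$-probability. Given the seed and $y^n$, this reads
$$\textstyle\prod_tq_t2^{-e_t}\le2\,\pp(x^n|y^n)\,2^{-(M-mn)}.$$
Hence $\sum_t(d_t-e_t)\le\imath(x^n;y^n)+S\lambda+1$. Each step costs $O(\log n)$ further bits. Coupling $\qq$ with $\pp$ costs another $\e$.
\end{proof}

We can now remove both the shared randomness and the probabilistic model of the source. For a joint type $\Pi$, we write $I(\Pi)$ for its mutual information.

\begin{thm}\label{main}
Fix finite alphabets $\X,\Y$ and $K>0$, and let $n$ be large enough. A randomized polynomial-time algorithm constructs, with probability at least $1-2^{-n}$, a deterministic polynomial-time encoder and decoder with the following property. For every $y^n\in\Y^n$ and every joint type $\Pi$ whose $\Y$-marginal is the type of $y^n$, the encoder, given $(y^n,\Pi)$, outputs a self-delimiting message of at most
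$$nI(\Pi)+n^{1/2-K/\log\log n}$$
bits. From this message the decoder computes an $x^n\in\X^n$ such that $(x^n,y^n)$ has joint type exactly $\Pi$.

With time $2^{(\log n)^{O(1)}}$, the second term can be replaced by $n^{1/3+\alpha}$, for any fixed $\alpha>0$.
\end{thm}
\begin{proof}
Fix $\Pi$. Let $k=|\X||\Y|$ and $m=\lceil2\log n\rceil$. Nonzero values of the marginal $\Pi_X$ are at least $1/n$. So there is a map $f$ from $\F_2^m$ to the support of $\Pi_X$ with $2^{-m}|f^{-1}(x)|\ge(1-\frac1n)\Pi_X(x)$ for all $x$. Consider the $m$-user BMAC
$$P(y|u):=\Pi_{Y|X}(y|f(u)),\qquad u\in\F_2^m,$$
whose table has polynomial size. The law of $(f(U),Y)$ is pointwise at least $(1-\frac1n)\Pi$. Under $\Pi^n$, the type $\Pi$ has probability at least $(n+1)^{-k}$ \cite{ck}. Hence $(f(U_i),Y_i)_{i\le n}$ has type $\Pi$ with probability at least $\frac14(n+1)^{-k}$. On this event, $\imath(U^n;Y^n)\le nI(\Pi)+2$.

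Apply Theorem~\ref{pol} with $B=k+1$ and with $K+1$ in place of $K$. Call a run of the scheme a \emph{success} if $f$, applied to the decoded inputs, gives a sequence having joint type $\Pi$ with $Y^n$, and if the message has at most $nI(\Pi)+\Delta_n/2$ bits. By Lemma~\ref{desc}, success has probability at least $\gamma:=\frac18(n+1)^{-k}$. Success forces $Y^n$ to have type $\Pi_Y$. So its probability is still at least $\gamma$ when $Y^n$ is uniform on this type class.

A \emph{trial} consists of a uniform permutation of the $n$ positions, together with all the shared and private randomness of a run. The encoder permutes $y^n$ before the run, and the decoder undoes the permutation. For each fixed $y^n$ of type $\Pi_Y$, a trial succeeds with probability at least $\gamma$.

For each $\Pi$, draw and store $\lceil n^2/\gamma\rceil$ independent trials. By the union bound, every pair $(y^n,\Pi)$ has a successful trial, except with probability $(n+1)^k|\Y|^ne^{-n^2}\le2^{-n}$. The encoder runs the stored trials until one succeeds. It sends $\Pi$ and the index of that trial, which takes $O(\log n)$ bits, followed by the message.

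The last claim follows in the same way from the last claim of Theorem~\ref{pol}.
\end{proof}

Fix a rational distortion measure on $\X\times\Y$ and a rational distortion level $d$. For a memoryless source on $\Y$, let $\e^*(n,L)$ be the smallest probability that the average distortion exceeds $d$, over all codes with at most $2^L$ codewords.

\begin{corol}\label{lossy}
For every fixed $K$, all large $n$ and every $L$, there is a fixed-length code of at most $L+\Delta_n$ bits, with polynomial-time encoding and decoding, whose excess distortion probability is at most $(1+\frac1n)\,\e^*(n,L)$ for every memoryless source on $\Y$.
\end{corol}
\begin{proof}
For a type $\Pi_Y$, let $R_n(\Pi_Y)$ be the minimum of $I(\Pi)$ over the joint types with this marginal and with distortion at most $d$. It is infinite if there is no such joint type. Call $\Pi_Y$ good if
$$nR_n(\Pi_Y)\le L+(2k+1)\log(n+1),$$
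where again $k=|\X||\Y|$. Theorem~\ref{main}, with $K+1$ in place of $K$, encodes every sequence of a good type within distortion $d$, using at most $L+\Delta_n$ bits.

Conversely, a word $x^n$ has joint type $\Pi$ with at most $2^{nH_\Pi(Y|X)}$ sequences, and the class of $\Pi_Y$ has at least $(n+1)^{-k}2^{nH_\Pi(Y)}$ elements. So one word covers at most a fraction $(n+1)^{2k}2^{-nR_n(\Pi_Y)}$ of that class. Any $2^L$ words therefore cover at most a fraction $\frac1{n+1}$ of a class that is not good. The source is uniform within each class. Hence $\e^*(n,L)$ is at least $\frac n{n+1}$ times the probability that the type is not good.
\end{proof}

No regularity condition enters Corollary~\ref{lossy}. In particular, whenever \eqref{disp} holds for optimal codes, it holds for polynomial-time codes, by the continuity of $Q^{-1}$. Marton's error exponent \cite{mar} is likewise attained at every rate where it is continuous. For fair coin flips, block length $o(1/\delta^2)$ suffices to come within $\delta$ of the rate $1-h(d)$.

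\begin{corol}\label{sim}
Let $W$ be a channel from $\Y$ to $\X$ with rational transition probabilities and capacity $C(W)$. With shared randomness, $W^n(\cdot|y^n)$ can be simulated exactly, for every input $y^n$, in polynomial time and with at most $nC(W)+\Delta_n$ bits of communication on average.
\end{corol}
\begin{proof}
As in \cite{bsst}, the encoder simulates the channel privately and keeps only the joint type $\Pi$. It applies a shared uniform permutation to $y^n$ and uses Theorem~\ref{main}, with $K+1$ in place of $K$. The decoder undoes the permutation. Given $\Pi$, the law of the result is invariant under the permutations that fix $y^n$. It is thus uniform on the conditional type class, as it is under $W^n$.

Let $q$ be the output law of $W$ when its input has law $\Pi_Y$. Then
$$I(\Pi)\le D(\Pi\|\Pi_YW)+\textstyle\sum_{x,y}\Pi(x,y)\log\frac{W(x|y)}{q(x)}.$$
The sum has mean at most $C(W)$. Each $\Pi$ has probability at most $2^{-nD(\Pi\|\Pi_YW)}$, so $n$ times the divergence has mean at most the entropy of the random type, which is $O(\log n)$.
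\end{proof}

\section{Coding for the Gaussian Source}
Since Theorem~\ref{pol} allows $O(\log n)$ virtual users and polynomially many outputs, it also covers finely quantized Gaussian test channels.

\begin{thm}\label{gauss}
Fix $K>0$ and a compact subinterval of $(0,1)$. Let $d$ be a rational in this interval and let $n$ be large enough. In the same computational sense as in Theorem~\ref{main}, every $y\in\mathbb{R}^n$ with $\|y\|^2=n$ can be described with $\frac n2\log\frac1d+\Delta_n$ bits and reproduced with squared error at most $nd$.
\end{thm}
\begin{proof}
Let $X^n$ and $Z^n$ have independent centered Gaussian coordinates of variances $1-d$ and $d$, and let $Y^n=X^n+Z^n$. Consider the event
$$\mathcal E:=\big\{nd-5\le\|Z^n\|^2\le nd-4,\ \ n\le\|Y^n\|^2\le n+1\big\}.$$
Given $Z^n$, the variable $\|Y^n\|^2$ has the law of $(\|Z^n\|+X_1)^2+(1-d)\chi^2_{n-1}$. The $\chi^2_n$ density is $\Omega(n^{-1/2})$ within $O(\sqrt n)$ of its mean. Using this twice, and restricting to $|X_1|\le1$, gives $\Pr(\mathcal E)=\Omega(1/n)$. On $\mathcal E$, the information density of the pair is
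$$\tfrac n2\log\tfrac1d+\tfrac{\log e}2\big(\|Y^n\|^2-\|Z^n\|^2/d\big)=\tfrac n2\log\tfrac1d+O(1).$$

Quantize each $X_i$ and each $Y_i$ into $2^m$ equiprobable intervals. For a suitable $m=O(\log n)$, all $2n$ variables fall in intervals of length at most $n^{-2}$, except with probability $n^{-2}$. The index of $X_i$ is uniform on $\F_2^m$, so the two indices are the input and the output of an $m$-user BMAC. Its transition probabilities are at least $n^{-O(1)}$. Rounding them to rationals with relative error $n^{-4}$ changes the probabilities below by a factor $1+o(1)$, and the information density by $o(1)$.

The likelihood ratio of the quantized pair, divided by that of the original pair, has mean at most 1. So quantization raises the information density by more than $2\log n$ with probability at most $n^{-2}$. Apply Lemma~\ref{desc} with $B=2$ and with $K+1$ in place of $K$, and let $\hat x$ be a point of the decoded cell. For a standard Gaussian input $Y^n$, with probability $\Omega(1/n)$, the message has at most $\frac n2\log\frac1d+\Delta_n/2$ bits and
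\begin{align*}
\Big\|\frac{\sqrt n\,Y^n}{\|Y^n\|}-\hat x\Big\|&\le\sqrt{nd-4}+\frac1{2\sqrt n}+O(n^{-3/2})\\
&\le\sqrt{nd}-\frac1{\sqrt n}.
\end{align*}

A uniform rotation and an independent $\chi_n$ radius turn any fixed point of the sphere into a standard Gaussian vector. They take the place of the permutation in a trial. By rounding and renormalizing, the encoder first moves $y$, by at most $1/(2\sqrt n)$, to one of $e^{O(n\log n)}$ points of the sphere. With $n^3$ stored trials, all these points are covered, except with probability $2^{-n}$. Finally, we store the rotations and radii with polynomially many bits. This alters the quantized input of a trial with exponentially small probability, and the remaining margin of $1/(2\sqrt n)$ absorbs the change in distance.
\end{proof}

For a unit variance Gaussian source, the encoder sends $\|y\|/\sqrt n$ rounded to a multiple $\sigma$ of $n^{-2}$. With probability tending to one, $\sigma$ is close to 1. It then applies Theorem~\ref{gauss} to $\sqrt n\,y/\|y\|$ at the level $(d-1/n)/\sigma^2$, and the decoder multiplies the result by $\sigma$. The squared error is at most $nd$, and the length is $\frac n2\log(\sigma^2/d)+o(\sqrt n)$. By the central limit theorem, excess distortion probability $\e$ is reached with
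$$\tfrac n2\log\tfrac1d+\sqrt{n/2}\;Q^{-1}(\e)\log e+o(\sqrt n)$$
bits, which is the optimal expansion \cite{ik,kv}.

\section{Discussion}
We have shown that polarization towards linear extremal channels, when it is required only for the realized output, can be made faster than the square-root limit of ordinary polarization, with posteriors computable in polynomial time. This closes the second-order gap between optimal and efficient lossy compression.

The result has three limitations. The degree of the polynomial is large and grows with $K$ and with the alphabets, so the codes are not proposed for practical use. The construction is randomized, although the codes it produces are deterministic. Exhaustive search gives an excess length of $O(\log n)$, and we do not know whether even $n^{1/2-\alpha}$, for a fixed $\alpha>0$, is possible in polynomial time.

The method does not give the dispersion of channel coding without feedback. The dimension of each subcube is known only to the party that sees the output of the BMAC. In compression this party is the encoder, which can adapt the length of its message to each block. In channel coding it is the receiver.

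\appendix
We prove Lemma~\ref{conc}. Consider one coordinate, which by symmetry we take to be a Bernoulli$(p)$ variable $\xi$ with $0<p<\frac12$. Coordinates with $p\in\{0,\frac12,1\}$ do not fluctuate. Let $L=\ln\frac{1-p}p$. The centered self-information of $\xi$, in nats, is $L(\xi-p)$. For $|\theta|\le\frac14$,
$$\ln\E e^{\theta L(\xi-p)}\le p\big(e^{\theta L}-1-\theta L\big)\le\tfrac12\theta^2pL^2e^{L/4}.$$
The ratio $pL^2e^{L/4}/\kappa(p)$ is continuous on $(0,\frac12)$. As $p\to0$ it is $O(p^{1/4}\ln^2p)$. As $p\to\frac12$ it stays bounded, because $L\sim2\beta$. The ratio is therefore bounded by an absolute constant.

By independence, the centered self-information of $W$ has logarithmic moment generating function at most $C\theta^2\Lambda$ for $|\theta|\le\frac14$. The Chernoff bound with $|\theta|=\min(\frac14,\frac{u\ln2}{2C\Lambda})$ gives the claim.

\end{document}
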